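# The Kelvin–Voigt inverse problem without geometric assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimension $n\ge3$, the displacement-to-traction map of the scalar Kelvin–Voigt equation determines arbitrary smooth elastic and viscous coefficients, both depending on space and time. Measurements on any open boundary patch suffice. No simplicity, convexity, nontrapping or analyticity is assumed.

## 1. Introduction

Let $\Omega\subset\mathbb R^n$ be a bounded connected smooth domain and let $T>0$. For real $a,b\in C^\infty([0,T]\times\overline\Omega)$ with $b>0$, consider
$$\partial_t^2\mathsf u-\operatorname{div}(a\nabla\mathsf u+b\nabla\partial_t\mathsf u)=0,\qquad \mathsf u|_{\partial\Omega}=\mathsf f,\qquad \mathsf u=\partial_t\mathsf u=0\ \text{ at }t=0 .$$
The displacement-to-traction map is $\mathsf T_{a,b}\mathsf f=(a\,\partial_\nu\mathsf u+b\,\partial_\nu\partial_t\mathsf u)|_{\partial\Omega}$.

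**Theorem 1.** *Let $n\ge3$ and let $\Gamma_0\subset\partial\Omega$ be nonempty and open. Suppose that $\mathsf T_{a_1,b_1}\mathsf f=\mathsf T_{a_2,b_2}\mathsf f$ on $(0,T)\times\Gamma_0$ whenever $\mathsf f|_{t=0}=0$ and $\partial_t\mathsf f\in C_c^\infty((0,T)\times\Gamma_0)$. Then $a_1=a_2$ and $b_1=b_2$ on $[0,T]\times\overline\Omega$.*

**Previous results.** Qiu, Fu, Ye and Zhou [QFYZ] proved uniqueness for $n\ge2$ under three additional hypotheses:

- both metrics $b_j(t,\cdot)^{-1}dx^2$ are simple at every time;
- data are given on the whole boundary;
- $a_j$ is independent of time.

Their proof builds on Feizmohammadi's theorem [F], which recovers a time-dependent conductivity and heat capacity from full data, also under simplicity. Other results either concern time-independent coefficients ([CK] for heat flow, [QFX] for $a=1$ and $b=b(x)$), or recover lower-order terms when the principal part is known ([LP], [ZDJ]).

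**What is new.** Theorem 1 removes all three hypotheses when $n\ge3$. To my knowledge it is new even for $a_1=a_2=0$, where it removes simplicity and full data from the unit heat capacity case of [F]. I do not treat $n=2$ or an unknown density.

**Method.** We replace products of forward and backward solutions by functions $U(t,x;s,y)$ that solve one equation in each set of variables. This idea comes from recent work on the elliptic Calderón problem [O], [CJLT], although no result of those papers is used. We construct $U$ by Hörmander's $L^2$ method [H].

The main new ingredient is a weight for the doubled system (Sections 3 and 4). It is noncharacteristic away from a small region, so the global geometry plays no role. It is also monotone in both time variables, which makes the memory term small as in [QFYZ]. The final localization, which uses an exponential weight and tangential directions, is modelled on Uhlmann and Vasy [UV].

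## 2. Reduction to a local problem

Write $\delta a=a_1-a_2$ and $\delta b=b_1-b_2$. Extend the coefficients to $t\in\mathbb R$ with bounded derivatives and $\inf b_j>0$. The velocity $v=\partial_t\mathsf u$ solves $P_jv=0$, where
$$P_jv=\partial_tv-\operatorname{div}(b_j\nabla v+a_j\nabla\partial_t^{-1}v),\qquad \partial_t^{-1}=\int_{-\infty}^t .$$
By Young's inequality,
$$\|e^{-\Psi}\partial_t^{-1}e^{\Psi}\|_{L^2\to L^2}\le 1/M\quad\text{if }\partial_t\Psi\ge M>0. \tag{1}$$
Hence the usual parabolic existence and regularity theory [LM] applies to causal solutions for $P_j$ and to anticausal solutions for the transpose $P_j^t$.

**Lemma 2.** *The differences $\delta a$ and $\delta b$ vanish to infinite order on $(0,T)\times\Gamma_0$.*

*Proof.* (Compare [QFYZ, Proposition 3.1].) Let $P_1v=0$ and $P_2^tp=0$, with $v$ causal, $p$ anticausal, and boundary data in $C_c^\infty((0,T)\times\Gamma_0)$. Green's formula and the hypothesis give
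$$\int(\delta b\,\nabla v+\delta a\,\nabla\partial_t^{-1}v)\cdot\nabla p=0. \tag{2}$$
Take boundary normal coordinates $(x',d)$, a covector $\xi$, and a real cutoff $\chi$ supported near a point of $(0,T)\times\Gamma_0$. Put $m_j=(|\xi|^2+1/b_j)^{1/2}|_{d=0}$ and
$$v^0=\chi e^{\tau^2t+i\tau\xi\cdot x'-\tau m_1d},\qquad p^0=\chi e^{-\tau^2t-i\tau\xi\cdot x'-\tau m_2d}.$$
Let $v,p$ have the same boundary data as $v^0,p^0$. Extend $d$ from $\operatorname{supp}\chi$ as the distance to a compact subset of $\Gamma_0$, and let $W=e^{-\tau^2t+c\tau d}$ with $c>0$ small. The energy estimate and (1) give
$$\|W\nabla(v-v^0)\|\le C\tau^{-1}\|WP_1v^0\|=O(\tau^{-1/2}),$$
whereas $\|W\nabla v^0\|=O(\tau^{1/2})$. The same holds for $p$.

Assume inductively that $\delta b=O(d^k)$ and, if $k\ge2$, that $\delta a=O(d^{k-2})$. Multiply (2) by $\tau^{k-1}$ and let $\tau\to\infty$. Since $\chi$ is arbitrary,
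$$\partial_d^k\delta b+(m_1+m_2)^2\partial_d^{k-2}\delta a=0\quad\text{at }d=0,$$
where the second term is absent for $k<2$. Varying $\xi$ shows that both terms vanish. ∎

Enlarge $\Omega$ across a compact part of $\Gamma_0$ to a smooth connected domain $\widetilde\Omega$. By Lemma 2, the coefficients extend smoothly with $\delta a=\delta b=0$ outside $\Omega$. From now on all solutions vanish on $\partial\widetilde\Omega$.

**Lemma 3.** *Let $I\Subset(0,T)$ be an open interval, and let $\mathcal O\subset\widetilde\Omega$ be a connected open set meeting $\widetilde\Omega\setminus\overline\Omega$. Suppose $\delta a=\delta b=0$ on $I\times\mathcal O$. If $v$ is causal, $p$ is anticausal, and $P_1v,P_2^tp\in L^2$ are supported in $I\times\mathcal O$, then $\int p\,(P_1-P_2)v=0$.*

*Proof.* We first show that a solution of $P_jv=0$ in $I\times\mathcal O$ vanishes there if it vanishes before $I$ and on $I\times B_r$ for some ball $B_r$.

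Assume $B_{2r}\Subset\mathcal O$, with centre $0$. Let $\phi=e^{-M(|x|+\vartheta(t))}$, with $\vartheta'>0$ and $M$ large. The classical parabolic Carleman estimate states that, for large $\tau$ and $v$ compactly supported away from $x=0$,
$$\sum_{j\le2}\tau^{3/2-j}\|e^{\tau\phi}\nabla^jv\|\le C\|e^{\tau\phi}(\partial_t-\operatorname{div}b\nabla)v\|.$$
(See [Y, §3]; time derivatives of $\phi$ contribute only lower-order terms.) By (1), the memory term can be absorbed. Cutting off near $|x|=2r$ and $t=\sup I$ gives $v=0$ wherever
$$|x|+\vartheta(t)<\min\{2r+\vartheta(\inf I),\ r+\vartheta(\sup I)\}.$$
As $\vartheta$ varies, these sets exhaust $I\times B_{2r}$. A chain of balls proves the claim. The same argument applies to $P_j^t$ with time reversed.

Now consider the form $\langle(P_2^{-1}-P_1^{-1})F,H\rangle$. It vanishes for smooth $F,H$ supported in $I\times(\widetilde\Omega\setminus\overline\Omega)$. Indeed, replacing $P_1^{-1}F$ inside $\Omega$ by the $P_2$-solution with the same trace preserves the flux, and so produces $P_2^{-1}F$. Unique continuation, first in $H$ and then in $F$, extends this vanishing to sources in $I\times\mathcal O$. Take $F=P_1v$ and $H=P_2^tp$. ∎

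Suppose Theorem 1 fails, and let $\mathcal K$ be the support of $(\delta a,\delta b)$. Choose $t_*\in(0,T)$ whose slice $\mathcal K_{t_*}$ meets $\widetilde\Omega$. Choose $x_*$ closer to $\mathcal K_{t_*}$ than to $\partial\widetilde\Omega$, and joined to $\widetilde\Omega\setminus\overline\Omega$ by a path avoiding $\mathcal K_{t_*}$. A neighbourhood of this path avoids $\mathcal K_t$ for $t$ in an interval $I_*\ni t_*$.

For large $M$, the function $|x-x_*|+M(t-t_*)^2$ attains its minimum on $\mathcal K$ at a point of $I_*\times\widetilde\Omega$. Make this point the origin, with $x_*$ on the positive $x_n$-axis. Then rescale by $(t,x)\mapsto(\varsigma^2t/b_1(0,0),\varsigma x)$, keeping the notation.

As $\varsigma\to0$, the domains and coefficients stay uniformly smooth, and $b_j\to1$, $a_j\to0$ in $C^\infty_{\rm loc}$. Given a small $L>0$, the following hold for all small $\varsigma$:

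- $0\in\mathcal K$, and $\mathcal K$ misses $[-3,3]\times\{x_n>L/4,\ |x|<10\}$;
- Lemma 3 applies to sources in $\omega=(-2,2)\times\{x_n>L/2,\ |x|<2\}$.

Fix $V\in C_c^\infty(\omega)$ with $V\ge0$ and $V=1$ on $\{x_n\ge L,\ |(t,x)|\le1\}$. Fix a bounded function $\varphi$ with bounded derivatives such that
$$\varphi=x_n-|x|^2/4-t^2$$
wherever the right side is at least $-1$, and $\varphi\le-1$ elsewhere. Then $\varphi\le L/4$ on $\mathcal K$, and $|(t,x)|\le3\sqrt L$ on $\mathcal K\cap\{\varphi\ge-L\}$.

## 3. The weight

Constants are chosen in this order: small $\kappa$; small $c_0,r_0$; $\theta\in(\frac12,1)$ close to $1$; small $\epsilon$; small $L$; large $\Lambda_*$; small $\varsigma$. All estimates are uniform for $\varsigma\le\varsigma_0(L)$. The symbol $o(1)$ denotes a quantity that is as small as desired when $\epsilon$ is small and the later constants are chosen accordingly.

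Call $(\Lambda,\tau,\varphi_0)$ *admissible* if
$$\Lambda\ge\Lambda_*,\qquad\log\tau\ge\Lambda^{3/4},\qquad|\varphi_0|\le L,\qquad|\delta b|\le C_0\tau^{-10}\ \text{ on }\{\varphi\ge\varphi_0\}.$$
Here $C_0$ is a fixed bound for $|\delta a|+|\delta b|+|\nabla\delta a|+|\nabla\delta b|$. Fix an admissible triple and put
$$h=1/\tau,\qquad \ell=h\Lambda,\qquad K=\Lambda^{1-\kappa},\qquad\varrho_0=hK,\qquad k_0=h\Lambda^{1-2\kappa}.$$

### Coordinates

Let $e\perp e_n$ be a unit vector. Give $\Sigma_t=\{\varphi(t,\cdot)=\varphi_0\}$ the metric $b_1^{-1}dx^2$. Let $z_1,\dots,z_{n-1}$ be Fermi coordinates on $\Sigma_t$, where $z_1$ is the signed distance from $\Sigma_t\cap e^\perp$ and the others are Euclidean coordinates of the foot point. Extend them to be constant along the spatial gradient lines of $\varphi$, and put $z_n=\varphi-\varphi_0$.

On $|(t,x)|\le r_0$, define $G_j^{il}=b_j\nabla z_i\cdot\nabla z_l$ and $G=G_1$. Since $\Sigma_t$ is a sphere of radius nearly $2$,
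$$Ge_1=e_1\ \text{ on }z_n=0,\qquad |G-I|+|\partial_nG^{11}-1|\le C(|(t,z)|+L). \tag{3}$$
Admissibility, interpolation and Taylor's formula give, for every multi-index $\nu$,
$$|\partial^\nu(G_2-G)|\le C_\nu\big(h^2+(z_n^-)^2\big),\qquad z_n^-=\max(-z_n,0). \tag{4}$$

### The local weight

In the box
$$\mathbb B=\{|t|,|s|,|x_i|,|y_i|<2\epsilon,\ |\varrho|<20\epsilon\},\qquad \varrho=\tau(s-t)+\varrho_0,$$
the letters $x,y$ denote the $z$-coordinates of two points. Define
$$k=\big(k_0,\ x-y-2(\varrho-\varrho_0)e_1\big)\in\mathbb R^{1+n},\qquad\lambda=(\varrho^2+|k|^2)^{1/2},\qquad\hbar=h/\lambda,\qquad E=\hbar^\kappa.$$
Thus $h\le\hbar\le\Lambda^{-1+2\kappa}$. Put $m=(x_n+y_n)/2$ and, for $\varrho>0$,
$$u=\frac k{2\varrho},\qquad\sigma=|u|^2+\theta m+\varrho^2.$$
Vectors in $\mathbb R^n$ are regarded as having zeroth component $0$.

Choose $g$, smooth on $(0,\infty)$, with $0<g'\le c_0$ and $(\sqrt\sigma g')'>0$, such that
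$$g=\tfrac45\sigma^{5/4}\ \text{ near }0,\qquad g=2c_0\sqrt{1+\sigma}-c_1\ \text{ for }\sigma\ge1.$$
For $g'$ one can take a smoothed minimum of $\sigma^{1/4}$ and $c_0(1+\sigma)^{-1/2}$.

We regularize $g$ as follows. Let $g_*$ be smooth and convex on $\mathbb R$, equal to $\frac45\sigma^{5/4}$ for $\sigma\ge1/50$, and affine with positive slope for $\sigma\le0$. Put $E_*=(h/\varrho)^\kappa$. Where $|u|\le1$ and $\sigma\le E_*/40$, interpret $g(\sigma)$ as $E_*^{5/4}g_*(\sigma/E_*)$. Set
$$F(k,\varrho,m)=\varrho\,g(\sigma)-\frac{\lambda E}{1-\kappa},\qquad\psi^0=x_1-y_1-\varrho+F,\qquad\psi=\psi^0+\ell(x_n+y_n).$$
For $\sigma\ge1$ we have $\varrho g=c_0\big(|k|^2+4\varrho^2(1+\theta m+\varrho^2)\big)^{1/2}-c_1\varrho$. This formula extends $F$ smoothly to $\varrho\le0$.

We regard $\psi$ and $\psi^0$ as functions of $(x,y,\varrho)$, so that
$$\psi_\varrho=-1+F_\varrho-2F_{k_1}=-1+O(c_0).$$
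A subscript $1$ or $2$ on a coefficient indicates evaluation at $(t,x)$ or $(s,y)$ respectively. Put
$$\Pi_1=\psi_x,\qquad\Pi_2=-\psi_y,\qquad q_j=G_j(\Pi_j,\Pi_j)+\psi_\varrho-V_j .$$

### The global weight

Let $\operatorname{sat}:\mathbb R\to[-\frac32\epsilon,\frac32\epsilon]$ be smooth, equal to the identity on $[-\epsilon,\epsilon]$, and constant near $\pm\infty$, with $0\le\operatorname{sat}'\le1$. Throughout, $\chi_0$ denotes a cutoff with values in $[0,1]$, supported in the unit ball and equal to $1$ on the ball of radius $\frac12$.

In the Euclidean variables, put $\mathcal X_i=\chi_0((t,x)/r_0)\operatorname{sat}(z_i)$, $\tilde\varrho=10\operatorname{sat}(\varrho/10)$, and
$$\hat\psi=\psi^0(\mathcal X(t,x),\mathcal X(s,y),\tilde\varrho)-2(\varrho-\tilde\varrho)+\ell\,\big(\varphi(t,x)+\varphi(s,y)\big).$$
Up to a constant, this equals $\psi$ on
$$\mathcal O_1=\{|(t,x)|,|(s,y)|<\epsilon/2,\ |\varrho|<10\epsilon\}.$$
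Let $\hat q_1=b_1|\nabla_x\hat\psi|^2+\hat\psi_\varrho-V_1$ and $\hat q_2=b_2|\nabla_y\hat\psi|^2+\hat\psi_\varrho-V_2$.

**Lemma 4.**

(a) *$F_{kk}\ge(\kappa E/\lambda)I$.*

(b) *On $\mathbb B$ we have $q_1\le-E/4$, unless $\varrho>0$, $|u|<\epsilon^{1/3}$ and $x_n+\varrho^2/4>E/5$ all hold.*

(c) *$\hat q_1\le-c_\epsilon<0$ if $|(t,x)|\ge\epsilon/4$ or $|\varrho|\ge5\epsilon$.*

*The same statements hold for $q_2$ and $\hat q_2$, with $(s,y)$ in place of $(t,x)$.*

*Proof.* (a) We have $(\varrho g)_{kk}=(g'I+2g''u\otimes u)/2\varrho$. The properties of $g$ give $g'\gtrsim E^{1/4}\langle u\rangle^{-1}$ and $g'+2|u|^2g''\gtrsim g'\langle u\rangle^{-2}$. Hence $(\varrho g)_{kk}\ge cE^{1/4}\lambda_{kk}\ge2E\lambda_{kk}$. The explicit formula gives the same bound for $\varrho\le0$. The second term of $F$ has Hessian $(\kappa E/\lambda)\,d\lambda\otimes d\lambda-E\lambda''$. Now use $\lambda\lambda''+d\lambda\otimes d\lambda=I$.

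(b), (c) Let $\rho=\psi^0_x-e_1=O(c_0)$. By (3) and (4), for every diagonal matrix $\vartheta$ with entries in $[0,1]$,
$$G_j\big(\vartheta(e_1+\rho),\vartheta(e_1+\rho)\big)\le1+2\rho_1+2|\rho|^2+z_n+\tfrac14|z_n|+Ch^2.$$
Also $\hat\psi_\varrho\le\psi^0_\varrho$. So in the chart, both $q_1$ and $\hat q_1$ are at most
$$z_n+\tfrac14|z_n|-V+\big(2|\rho|^2+F_\varrho\big)+O(\ell),$$
with an additional $O(\epsilon)$ where $|(t,x)|\ge r_0/2$. Outside the chart, $\hat q_1\le-\frac12$.

The function $\mathcal G=2\sigma g'-g-2\sigma g'^2$ has derivative $2\sqrt\sigma(\sqrt\sigma g')'(1-2g')>0$. Thus $\mathcal G\gtrsim\min(\sigma^{5/4},1)$.

If $|u|\ge\epsilon^{1/3}$, then
$$2|\rho|^2+F_\varrho\le-\mathcal G(\sigma)+O(\epsilon g'+E)\le-c\epsilon^{5/6}.$$
The same bound holds for $\varrho\le0$, because $c_1-2c_0^2=\mathcal G(\infty)>0$.

If $|u|\le\epsilon^{1/3}$, put $T_0=|z_n|+\varrho^2+E$. The contribution of $\varrho g$ to $2|\rho|^2+F_\varrho$ is negative when $|u|^2\ge CT_0$, and is $O(T_0^{5/4})$ otherwise. (For $\hat q_1$, use $\mathcal X_n$ in place of $z_n$ in $T_0$.) Hence
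$$2|\rho|^2+F_\varrho+O(\ell)\le-\tfrac34E+o(1)(|z_n|+\varrho^2).$$

Finally, at each point of the chart either $V=1$ or $z_n\le2L-|(t,x)|^2/4$ in Euclidean variables, and $\varrho\ge5\epsilon$ forces $|u|\ge\frac12$. These facts give (b) and (c). ∎

## 4. The local estimate

Functions are real in this section. On $\mathbb B$ let
$$\begin{aligned}\mathsf A_1&=h^2e^{-\tau\psi}(\partial_t-\operatorname{div}_xG_1\nabla_x)e^{\tau\psi}+V_1,\\ \mathsf A_2&=h^2e^{-\tau\psi}(-\partial_s-\operatorname{div}_yG_2\nabla_y)e^{\tau\psi}+V_2.\end{aligned}$$
Let $\gamma_1=h^{7/16}1_\omega(t,x)$ and $\gamma_2=h^{7/16}1_\omega(s,y)$. For $f_1,f_2\in C_c^\infty(\mathbb B)$ put
$$\alpha_1=f_1,\quad\alpha_2=-f_2,\quad\xi_1=-h\nabla_xf_1,\quad\xi_2=-h\nabla_yf_2,\quad\beta=(\alpha_1-\alpha_2)/\lambda .$$
Write $J_j=(\alpha_j,\xi_j)$ and $J=(J_1,J_2)$. Fix $i\in\{1,2\}$ and define
$$\begin{aligned}
\mathcal C&=\sum_{j,l}\langle[\mathsf A_l,\mathsf A_j^*]f_j,f_l\rangle,\\
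\mathcal P&=\sum_j\big(\|\mathsf A_jf_j\|^2+\|\gamma_jf_j\|^2\big)+\|\hbar^{1/8}\mathsf A_i(f_1+f_2)\|^2,\\
\mathcal E&=\lambda^{-1}\big(|J_1-J_2|^2+(\lambda+y_n^-)^2|J|^2\big).
\end{aligned}$$

**Proposition 5.** $\displaystyle h\int\hbar^{1/20}\mathcal E\le\mathcal C+\tfrac14\mathcal P$.

*Proof.* Write $[\![M]\!]=M_1-M_2$. Call a function *tame* if it and its iterated derivatives along
$$\lambda\nabla_x,\qquad\lambda h\partial_t,\qquad\nabla_x+\nabla_y,\qquad h(\partial_t+\partial_s) \tag{5}$$
are $O(\hbar^{-C\kappa})$. The exponent $C$ may depend on the number of derivatives, but not on $\kappa$. Only finitely many derivatives are used, so we may assume $C\kappa<1/100$ throughout. The implied constants in tame bounds may depend on $\epsilon$ and $L$.

A pair $(M_1,M_2)$ is *matched* if $M_1$, $M_2$ and $[\![M]\!]/\lambda$ are tame. The functions $F/\lambda$, $\ell/\lambda$ and $(x-y)/\lambda$ are tame. Hence $(\Pi_1,\Pi_2)$ is matched, and so are the values at $(t,x)$ and $(s,y)$ of any smooth coefficient.

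**Step 1: the Levi form.** Let $H=(\dot x,\dot y,\dot\varrho)$, where
$$\dot x=-2G_1(\Pi_1\alpha_1+\xi_1),\qquad\dot y=-2G_2(\Pi_2\alpha_2+\xi_2),\qquad\dot\varrho=\alpha_2-\alpha_1.$$
A dot will always denote the derivative along $H$. Define
$$\mathcal L=\psi''(H,H)+[\![\,(\phi-2G\Pi\cdot\nabla V)\alpha^2+Q(\xi,\xi)\,]\!],$$
where
$$\phi=2\sum_l(G\Pi)_l(\partial_lG)(\Pi,\Pi),\qquad Q(\xi,\xi)=\sum_l\big(4(G\xi)_l(\partial_lG)(\Pi,\xi)-2(G\Pi)_l(\partial_lG)(\xi,\xi)\big).$$
We claim that
$$\Big|\mathcal C-2h\int\mathcal L\Big|\le Ch\int\hbar^{1-C\kappa}\mathcal E. \tag{6}$$

In the variables $X=(\tau t,x,\tau s,y)$, the symbol of $\mathsf A_j$ is $\mathsf p_j(X,Z)$ with $\operatorname{Re}Z=\psi'$, where $\mathsf p_j$ is a real polynomial in $Z$. By the Poisson bracket formula, $[\mathsf A_l,\mathsf A_j^*]$ has principal symbol
$$2h\Big(\psi''(\partial_Z\mathsf p_l,\overline{\partial_Z\mathsf p_j})+\delta_{jl}\operatorname{Re}\big(\partial_X\mathsf p_j\cdot\overline{\partial_Z\mathsf p_j}\big)\Big).$$
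This is the symbol of $2h\int\mathcal L$, apart from terms containing time derivatives of $G_j$ and $V$. Those terms contribute $O(h^2)\int|J|^2$, which is allowed in (6).

The commutators are spatial operators of order two, and their second-order coefficients are given exactly by the bracket. So the remainder is the quadratic form of a matrix of *first-order* spatial operators.

Suppose first that $G_2=G$. Let $\mathcal D$ be the algebra generated by tame functions and $\hbar$ times the fields (5). Then
$$\mathsf A_1\in\mathcal D,\qquad\mathsf A_2-\mathsf A_1\in\lambda\mathcal D,\qquad[\lambda^j\mathcal D,\lambda^l\mathcal D]\subset\hbar\lambda^{j+l}\mathcal D.$$
The form $\mathcal C$ is unchanged if $(\mathsf A_1,\mathsf A_2;f_1,f_2)$ is replaced by $(\mathsf A_1,\mathsf A_2-\mathsf A_1;\lambda\beta,f_2)$. So, as forms in $(\beta,\alpha_2)$, both $\mathcal C$ and $2h\int\mathcal L$ have entries in $h\lambda\mathcal D$. Their symbols agree, so the remainder has entries in $h\lambda\hbar\mathcal D$.

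Put $\mathsf D=h\nabla_x$ and $\mathsf N=\hbar(\nabla_x+\nabla_y)$. Integration by parts reduces the diagonal first-order terms to order zero, and the off-diagonal ones to multiples of $\beta\,\mathsf D\alpha_2$ and $\beta\,\mathsf N\alpha_2$. Now
$$\mathsf D\alpha_2=-\xi_1-\mathsf D(\lambda\beta),\qquad\lambda\mathsf N\alpha_2=-[\![\xi]\!]-\mathsf D(\lambda\beta),$$
and $\beta\,\mathsf D\beta$ again integrates to order zero. This proves (6) when $G_2=G$.

In general, the remainder is a quadratic form in $J$ whose coefficients are $\hbar^2$ times tame polynomials in derivatives of $G_1$ and $G_2$. By (4), replacing $G$ by $G_2$ changes its density by $O(\hbar^{2-C\kappa}(\lambda+y_n^-)^2|J|^2)$. This proves (6).

**Step 2: negligible terms.** Call a density $D$ *negligible* if
$$\Big|\int D\Big|\le C\int\hbar^{1/10}\mathcal E+C\Lambda^{-1/20}h^{-1}\mathcal P.$$
Tame multiples of $V_j\alpha_j^2$ and $\alpha_j^2\nabla V_j$ are negligible, because $\gamma_j^2/h\ge\hbar^{-1/8}$ on their supports.

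Write $\nabla_1=\nabla_x$, $\nabla_2=\nabla_y$, and
$$X_1=h\partial_t-2G_1\Pi_1\cdot\nabla_x,\qquad X_2=-h\partial_s+2G_2\Pi_2\cdot\nabla_y.$$
Integration by parts gives
$$\int M\big(G_j(h\nabla_jv,h\nabla_jv)-q_jv^2\big)=\int Mv\,\mathsf A_jv+\frac12\int\big(hX_jM+h^2\operatorname{div}_jG_j\nabla_jM\big)v^2. \tag{7}$$
We always estimate the first term on the right by
$$|Mv\,\mathsf A_jv|\le h^{-1}\hbar^{1/2}|\mathsf A_jv|^2+\lambda\hbar^{1/2}M^2v^2.$$

By Lemma 4(b), there is a tame cutoff $0\le\chi\le1$ such that $q_1,q_2\le-E/4$ wherever $\chi\neq1$, and $\chi$ is supported in
$$\mathcal U=\{\varrho>0,\ |u|<2\epsilon^{1/3},\ \max(x_n,y_n)+\varrho^2/4>E/10\}.$$
Apply (7) in three ways:

- with $v=\alpha_j$ and $M=(1-\chi)\hbar^{-C\kappa}\lambda$;
- with $j=i$, $v=\lambda\beta$ and $M=(1-\chi)\hbar^{-C\kappa}/\lambda$;
- with $v=\alpha_j$ and $M=\hbar^{-C\kappa}\big((y_n+2\lambda)^-\big)^2/\lambda$, on whose support $x_n,y_n\le-\lambda$.

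In each case $q_j\le-E/4$ on the support of $M$. It follows that
$$(1-\chi)\hbar^{-C\kappa}\mathcal E_0\ \text{ is negligible, where }\ \mathcal E_0=\lambda\beta^2+\lambda^{-1}(\lambda+y_n^-)^2|J|^2. \tag{8}$$

On the other hand,
$$\dot k=-2G_1[\![\xi]\!]+\hbar^{-C\kappa}O\big(\lambda|\beta|+(\lambda+y_n^-)|J|\big).$$
So Lemma 4(a) and tameness give $\mathcal L\ge cE\,\mathcal E-C\hbar^{-C\kappa}\mathcal E_0$ everywhere. By (8), $(1-\chi)\mathcal L\ge c(1-\chi)E\,\mathcal E$ up to a negligible density. It remains to treat $\chi\mathcal L$.

On $\mathcal U$, write $D\equiv D'$ if $\chi M(D-D')$ is negligible for every tame $M$. Write $D\preceq D'$ if $D\le D''\equiv D'$ for some $D''$.

On $\mathcal U$ we have $y_n^-\lesssim\lambda$, so $(G_1,G_2)$ is matched. For every matched pair $M$,
$$[\![\alpha\,M\cdot\xi]\!]\equiv0,\qquad[\![M(G(\xi,\xi)-q\alpha^2)]\!]\equiv0. \tag{9}$$
To see this, integrate the first expression by parts and apply (7) to the second. Apart from the terms containing $\mathsf A_j\alpha_j$, each gives $\hbar[\![M'\alpha^2]\!]$ with $M'$ matched, and this is $O(\hbar^{1-C\kappa}\mathcal E)$. Note that $(\varrho M,0)$ and $(0,\varrho M)$ are matched whenever $M$ is tame.

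**Step 3: sizes on $\mathcal U$.** From here on, implied constants are independent of $\theta$, $\epsilon$ and $L$. On $\mathcal U$,
$$\sigma\ge\tfrac14(|u|^2+\varrho^2)+E/20,$$
so $g=\frac45\sigma^{5/4}$ there. Put $r=\sqrt\sigma$ and $\Gamma=\theta g'+2\ell/\varrho$. Then
$$|u|,\varrho\lesssim r,\qquad|x_n|,|y_n|,E\lesssim r^2,\qquad g'=r^{1/2}=o(1),\qquad g''=g'/4r^2,$$
$$y_n^-,\ |x_n-y_n|\lesssim\varrho r,\qquad|x-y|\lesssim\varrho(1+\Gamma),\qquad \ell\lesssim r^2.$$
Writing $u'$ for the last $n$ components of $u$, we also have
$$\Pi_{1,2}=e_1+(g'+O(E))u'\pm\tfrac12\varrho\Gamma e_n .$$

If a smooth function $\Phi(t,x,\Pi)$ vanishes at $x_n=0$, $\Pi=e_1$, then Taylor's formula gives
$$\Phi_j=\partial_\Pi\Phi\cdot(\Pi_j-e_1)+O(r^2),\qquad[\![\Phi]\!]=\varrho\Gamma\,\partial_{\Pi_n}\Phi+O(\varrho r(1+\Gamma)),$$
with derivatives taken at $x_n=0$, $\Pi=e_1$. By (3), this applies to $\nu:=G\Pi-e_1$, to $G(\Pi,\Pi)-1$, and to $\phi$. For the last of these, $\partial_\Pi\phi=2e_n+o(1)$. By (4), the difference $G_2-G$ fits within the errors. Therefore
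$$\begin{gathered}
\nu_j=O(g'r),\qquad[\![\nu]\!]=O(\varrho\Gamma),\\
q_1+V_1=x_n-E+o(r^2),\qquad[\![q+V]\!]=O(\varrho r(1+\Gamma)),\\
\tfrac12(\phi_1+\phi_2)=2g'u_n+o(g'r),\qquad[\![\phi]\!]=(2+o(1))\varrho\Gamma .
\end{gathered} \tag{10}$$

Let $p_j=G_j\xi_j$, and define
$$\varrho Y=[\![p+(\nu-u)\alpha]\!],\qquad\varrho d=[\![\alpha^2]\!],\qquad B=\frac{\alpha_1+\alpha_2}2,\qquad N^2=\frac{\alpha_1^2+\alpha_2^2}2=B^2+\frac{\dot\varrho^2}4,$$
$$\mathsf n^2=N^2+r^{-2}(|\xi_1|^2+|\xi_2|^2),\qquad\mathcal N=\mathsf n\big(|Y|+\sqrt E|\beta|+(1+\Gamma)\mathsf n\big).$$
Since $q_j\le Cr^2$, (9) gives
$$\varrho\,\mathsf n^2\preceq C\varrho N^2. \tag{11}$$

Let $(S_1,S_2)$ be a matched pair of bounded symmetric forms on $\mathbb R^{1+n}$ with $[\![S]\!]=O(\varrho(1+\Gamma))$. Evaluate $S_j$ on the vector $p_j+(\nu_j-u)\alpha_j$. These two vectors are $O(r\mathsf n)$ and differ by $\varrho Y$, so the two values differ by $O(\varrho r\mathcal N)$. Expanding and using (9),
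$$[\![S(p,p)]\!]+S_1(\nu_1-u,\nu_1-u)\,\varrho d\equiv O(\varrho r\mathcal N). \tag{12}$$

Take $S=1\oplus G^{-1}$. By (9) and (10),
$$[\![S(p,p)]\!]\equiv(q_1+V_1)\varrho d+O(\varrho r\mathcal N).$$
Also $(E+10\varrho^2)\varrho d=O(\varrho r\mathcal N)$. Adding this to (12), the coefficient of $\varrho d$ becomes the tame function $x_n+|u|^2+10\varrho^2+o(r^2)$, which is at least $r^2/3$. Divide by it, and then use (12) again with $S(p,p)=Q(\xi,\xi)$. We obtain
$$\varrho d\equiv O(\varrho\mathcal N/r),\qquad[\![Q(\xi,\xi)]\!]\equiv O(\varrho r\mathcal N). \tag{13}$$

**Step 4: positivity on $\mathcal U$.** Direct computation gives
$$\dot u=-Y,\qquad\dot m=-\sum_j(p_j+\nu_j\alpha_j)_n,\qquad\dot\sigma=-2u\cdot Y+\theta\dot m+2\varrho\dot\varrho,$$
$$\dot m\dot\varrho=2[\![\alpha p_n+\nu_n\alpha^2]\!]-2\varrho BY_n-\varrho u_nd,$$
$$(\varrho g)''(H,H)=g'\big(2\varrho|Y|^2+2\theta\dot m\dot\varrho+6\varrho\dot\varrho^2\big)+\varrho g''\dot\sigma^2 .$$
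The second term of $F$ contributes at least $\varrho E(\frac\kappa2\beta^2-C|Y|^2)$ to $\psi''(H,H)$. Moreover,
$$[\![\phi\alpha^2]\!]=\tfrac12(\phi_1+\phi_2)\varrho d+[\![\phi]\!]N^2.$$
Add these contributions, using (9), (10), (13) and $r=g'^2$. This gives the key inequality
$$\begin{aligned}
\mathcal L\succeq{}&2\varrho g'\Big(|Y-\theta Be_n|^2+\theta N^2-\theta^2B^2+(1-\theta)u_nd+3\dot\varrho^2\Big)\\
&+\varrho g''\dot\sigma^2+\tfrac\kappa2\varrho E\beta^2+4\ell N^2-o(1)\,\varrho\big(g'\mathcal N+g'|Y|^2+\Gamma N^2\big).
\end{aligned}$$
Put
$$\mathsf Z^2=|Y-\theta Be_n|^2+\dot\varrho^2+\dot\sigma^2/r^2+E\beta^2,\qquad\mathsf t=|u_n|/r\le2.$$
Then $\mathcal N\le C\mathsf n\mathsf Z+C(1+\ell/\varrho)\mathsf n^2$. By (11) and (13),
$$\mathcal L\succeq\varrho g'\Big(\tfrac15\mathsf Z^2+(1-\theta-o(1))N^2-C(1-\theta)\,\mathsf t\mathcal N\Big)+3\ell N^2. \tag{14}$$

The term $\dot\sigma^2$ in $\mathsf Z^2$ controls the remaining error. Indeed,
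$$B\dot\sigma=-2\theta u_nB^2-\theta\sum_j\alpha_jp_{j,n}+O(r\mathsf Z\mathsf n+g'rN^2).$$
Multiply by $\varrho u_n/r^2$. The sum becomes negligible by (9), so
$$\varrho\,\mathsf t^2N^2\preceq C\varrho(\mathsf t\mathsf n\mathsf Z+\mathsf Z^2+g'N^2).$$
With (11) and Cauchy's inequality, this gives $\varrho\,\mathsf t^2\mathsf n^2\preceq C\varrho(\mathsf Z^2+g'N^2)$. Hence, for every $\eta>0$,
$$\varrho\,\mathsf t\mathcal N\preceq\varrho\big(\eta N^2+C_\eta(\mathsf Z^2+g'N^2)\big)+C\ell N^2.$$
Insert this in (14). Choose $\eta$ small, then $\theta$ so that $(1-\theta)C_\eta$ is small, and then $\epsilon$. We obtain
$$\mathcal L\succeq\varrho g'\Big(\tfrac1{10}\mathsf Z^2+\tfrac{1-\theta}2N^2\Big)\succeq c_\theta\,\hbar^{C\kappa}\mathcal E.$$
The last step uses (11), $r^2\gtrsim\hbar^\kappa$, and the definition of $Y$. Together with (6) and Step 2, this proves the proposition. ∎

Taking $f_2=0$, $i=1$, or $f_1=0$, $i=2$, gives
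$$\|\hbar^{21/40}v\|^2\le\|\mathsf A_j^*v\|^2+\|\gamma_jv\|^2. \tag{15}$$
This inequality has no derivatives in the other pair of variables, so it holds for each fixed value of that pair.

## 5. Solving the doubled system

We return to Euclidean variables. Put
$$\mathfrak d=(\tau^2\delta b,\delta a),\qquad D_*=|\mathfrak d|+h|\nabla\mathfrak d|,\qquad w(s,y)=\tau\hat\psi(s,y;s,y).$$
The function $w$ does not depend on the vector $e$, and $|w-2\Lambda\varphi|\le2K$. Let $\mathsf M$ be the maximum of $e^wD_*$ over $|s|\le2$, attained at $(t_0,y_0)$. Set
$$\Psi=\tau\hat\psi+\log\varpi,\qquad\varpi=\langle\tau^{1/2}(s-t_0)\rangle^{-1}\langle y\rangle^{-n}.$$
Then $\partial_t\Psi\ge\tau^2/4$ and $-\partial_s\Psi\ge\tau^2/4$.

On $\mathcal H=L^2((\mathbb R\times\widetilde\Omega)^2)$, consider the commuting operators
$$\mathbf A_1=h^2e^{-\Psi}(P_1)_{t,x}e^\Psi+V_1,\qquad\mathbf A_2=h^2e^{-\Psi}(P_2^t)_{s,y}e^\Psi+V_2.$$
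The domain $\mathcal W_1$ of $\mathbf A_1$ has norm $\|v\|+\|h^2\partial_tv\|+\|h^2\nabla_x^2v\|$ and carries the Dirichlet condition in $x$. Define $\mathcal W_2$ in the same way, and let $\mathcal W=\mathcal W_1\cap\mathcal W_2$.

Let $\mathbf A_j^\circ$ be $\mathbf A_j$ without its memory term. By (1), the difference and its formal adjoint are $O(h^2)$ as maps $\mathcal W_j\to\mathcal H$. Finally, put
$$\mathcal I(U)=\int_{|s|\le2}\int_{\widetilde\Omega}\big[(P_1-P_2)_{t,x}U\big](s,y;s,y)\,dy\,ds,$$
$$\mathcal O_2=\{|(t,x)|,|(s,y)|<\epsilon/4,\ |\varrho|<5\epsilon\}.$$
Write $\|\cdot\|_{(j)}$ for the Sobolev norm of order $j$ built from $h^2\partial_t$, $h^2\partial_s$, $h\nabla_x$ and $h\nabla_y$.

**Proposition 6.** *There is $j_0=j_0(n)$ such that every $v_0\in C_c^\infty(\mathcal O_2)$ satisfies*
$$|\mathcal I(e^\Psi v_0)|\le C\,\mathsf M\,h^{1/4-(n+2)/2}\,\mathrm{Err},$$
*where*
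$$\mathrm{Err}=\|\hbar^{-1}\mathbf A_1^\circ v_0\|+\|\mathbf A_1^\circ v_0\|_{(j_0)}+h^{-1}\|(\mathbf A_2^\circ-\mathbf A_1^\circ)v_0\|+h\|v_0\|_{(j_0+2)}.$$

*Proof.* We may take $v_0$ real. To allow sources in $\omega$, we use the complex
$$\mathbf T(v,v_1,v_2,v_3)=(\mathbf A_1v+\gamma_1v_1,\ \mathbf A_2v+\gamma_2v_2,\ \mathbf A_1v_2+\gamma_1v_3,\ \mathbf A_2v_1+\gamma_2v_3),$$
$$\mathbf S\mathbf f=\mathbf A_1f_2+\gamma_1\tilde f_2-\mathbf A_2f_1-\gamma_2\tilde f_1,\qquad\mathbf f=(f_1,f_2,\tilde f_1,\tilde f_2).$$
Here $\mathbf T$ has domain $\mathcal W\times\mathcal W_2\times\mathcal W_1\times\mathcal H$, and $\mathbf S$ is defined weakly by testing against $\mathcal W$. Both operators are closed, $\mathbf{ST}=0$, and
$$\mathbf T^*\mathbf f=(\mathbf A_1^*f_1+\mathbf A_2^*f_2,\ \gamma_1f_1+\mathbf A_2^*\tilde f_2,\ \gamma_2f_2+\mathbf A_1^*\tilde f_1,\ \gamma_1\tilde f_1+\gamma_2\tilde f_2).$$
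Let $\mathcal Q=\|\mathbf T^*\mathbf f\|^2+\|\mathbf S\mathbf f\|^2$. We first prove that, on $\operatorname{Dom}\mathbf T^*\cap\operatorname{Dom}\mathbf S$,
$$\Lambda^{1/4}h\|\mathbf f\|+\|\hbar(f_1+f_2)\|_{L^2(\mathcal O_2)}\le C\mathcal Q^{1/2}. \tag{16}$$

*Regularity.* For $M\ge1$ let
$$B_1=h^2(\partial_t-\operatorname{div}_xb_1\nabla_x)+M,\qquad B_2=h^2(-\partial_s-\operatorname{div}_yb_2\nabla_y)+M.$$
Parabolic maximal regularity says that $B_j$ and $B_j^*$ are isomorphisms $\mathcal W_j\to\mathcal H$, and that
$$\|v\|_{\mathcal W_j}+M^{1/2}\|h\nabla_jv\|+M\|v\|\le C\|B_jv\|,$$
with the same bound for $B_j^*$. The operators $B_1$ and $B_2$ act on different tensor factors. Their polar decompositions reduce
$$\begin{pmatrix}B_1^*&B_2^*\\-B_2&B_1\end{pmatrix}\quad\text{to}\quad\begin{pmatrix}|B_1|&|B_2|\\-|B_2|&|B_1|\end{pmatrix}$$
by unitary factors. So the first matrix is an isomorphism $\mathcal W^2\to\mathcal H^2$ with the same bounds.

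For fixed large $M$, this remains true with $\mathbf A_j+M$ in place of $B_j$, and for the formal adjoint matrix. Weak solutions are therefore strong, and
$$\|f\|_{\mathcal W}+\|\tilde f_1\|_{\mathcal W_1}+\|\tilde f_2\|_{\mathcal W_2}\le C(\mathcal Q^{1/2}+\|\mathbf f\|).$$
Consequently, errors that are $O(h)$ as maps $\mathcal W_j\to\mathcal H$ can be absorbed in (16). This allows us to drop the memory terms and $\varpi$. It also allows us to use a fixed partition of unity in $(t,x)$, $(s,y)$ and $\varrho$, and to replace $\mathbf A_j$ by $\mathsf A_j$ on $\mathcal O_1$.

*One-variable estimate.* The same localization, Lemma 4(c), and (15) with the other point frozen at its value under $\mathcal X$ give the global bound
$$h^{21/40}\|v\|\le C(\|\mathbf A_j^*v\|+\|\gamma_jv\|). \tag{17}$$

*Pieces on which $\hat q_1\le-c_\epsilon$.* Here $\mathbf A_1$ is coercive, and
$$\langle\mathbf A_1^*f_1+\mathbf A_2^*f_2,f_1\rangle+\langle\mathbf A_1f_2-\mathbf A_2f_1,f_2\rangle=\sum_j\langle\mathbf A_1f_j,f_j\rangle .$$
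Hence
$$\|f\|\lesssim\mathcal Q^{1/2}+h^{7/16}\|\tilde f\|,\qquad\|\tilde f_1\|+\|\gamma_2\tilde f_2\|+\|\mathbf A_2^*\tilde f_2\|\lesssim\mathcal Q^{1/2}+h^{7/16}\|f\|.$$
Since $7/8>21/40$, (17) gives $h^{21/40}\|\mathbf f\|\lesssim\mathcal Q^{1/2}$. Pieces on which $\hat q_2\le-c_\epsilon$ are symmetric. By Lemma 4(c), these two kinds of pieces cover the complement of $\mathcal O_1$, and they can be taken disjoint from $\mathcal O_2$.

*The piece in $\mathcal O_1$.* Expanding the squares gives the identity
$$\begin{aligned}\mathcal Q=\mathcal C&+\sum_j\big(\|\mathsf A_jf_j\|^2+\|\gamma_jf_j\|^2+\|\mathsf A_j^*\tilde f_j\|^2+\|\gamma_j\tilde f_j\|^2\big)\\&+\|\mathsf A_1f_2+\gamma_1\tilde f_2\|^2+\|\mathsf A_2f_1+\gamma_2\tilde f_1\|^2 .\end{aligned}$$
We have $\hbar^{1/4}\gamma_1^2\le\hbar^{9/8}\ll\hbar^{21/20}$. So (15) and Proposition 5 with $i=1$ give
$$C\mathcal Q\ge h\int\hbar^{1/20}\mathcal E+\|\hbar^{21/40}\tilde f\|^2.$$
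Since $h\lambda\hbar^{1/20}\ge\Lambda^{1/2}h^2$ and $h\hbar^{1/20}/\lambda\ge\hbar^2$, this proves (16).

*Correction.* Put $\mathbf v_0=(v_0,0,0,0)$. Then
$$\langle\mathbf{Tv}_0,\mathbf f\rangle=\langle\mathbf A_1v_0,f_1+f_2\rangle+\langle(\mathbf A_2-\mathbf A_1)v_0,f_2\rangle.$$
By (16), this is at most $C\,\mathrm{Err}\,\|\mathbf T^*\mathbf f\|$ in absolute value for $\mathbf f\in\ker\mathbf S\cap\operatorname{Dom}\mathbf T^*$. Both sides vanish on $(\ker\mathbf S)^\perp$, so the bound holds on all of $\operatorname{Dom}\mathbf T^*$. The Riesz theorem gives $\mathbf R=(R,\dots)$ with $\mathbf{TR}=\mathbf{Tv}_0$ and $\|\mathbf R\|\le C\,\mathrm{Err}$.

For almost every $(s,y)$, we have $\mathbf A_1R=\mathbf A_1v_0$ outside $\omega$. In the variables $(\tau^2t,\tau x)$ this is a uniformly parabolic equation with uniformly smooth coefficients and $O(h^2)$ memory. Apply parabolic regularity up to the Dirichlet boundary, with cutoffs in $x$ only, and then Sobolev embedding. At spatial distance at least $L/4$ from $\omega$, this gives
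$$\sum_{j\le2}\sup_{t,x}|(h\nabla_x)^jR|\le Ch^{-(n+2)/2}\big(\|R(\cdot\,;s,y)\|+\|\mathbf A_1v_0(\cdot\,;s,y)\|_{(j_0)}\big).$$
On the diagonal $e^\Psi D_*\le\mathsf M\varpi$, and $\|\varpi\|_{L^2}\le Ch^{1/4}$. Therefore
$$|\mathcal I(e^\Psi R)|\le C\mathsf Mh^{1/4-(n+2)/2}\,\mathrm{Err}.$$

It remains to show that $\mathcal I(U)=0$ for $U=e^\Psi(v_0-R)$. The weight decays exponentially as $t\to-\infty$ and as $s\to+\infty$. So $\mathbf T(\mathbf v_0-\mathbf R)=0$ implies
$$U=\big((h^2P_1+V)^{-1}\otimes(h^2P_2^t+V)^{-1}\big)\mathfrak c\quad\text{for some }\mathfrak c\in L^2(\omega\times\omega),$$
where the first inverse is causal and the second anticausal. By the same regularity argument, $\mathcal I(U)$ is a continuous functional of $\mathfrak c$. It vanishes when $\mathfrak c$ is a product, by Lemma 3 and because $\operatorname{supp}V\subset\omega$. Hence it vanishes for all $\mathfrak c$. ∎

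## 6. Proof of Theorem 1

**Lemma 7.** *For small $\varsigma$ there is an admissible triple such that*
$$\varphi(t_0,y_0)-\varphi_0\ge\Lambda^{-\kappa/2},\qquad D_*(t_0,y_0)\ge\tau^{-200}.$$

*Proof.* Work on $|t|\le2$, and let
$$D=C_0^{-1}(|\delta a|+|\delta b|+|\nabla\delta a|+|\nabla\delta b|)\le1.$$
Let $p_\Lambda$ maximize $\mathcal J_\Lambda=\Lambda\varphi+\log D$, and put $\mathfrak m(\Lambda)=\mathcal J_\Lambda(p_\Lambda)/\Lambda$. This function is continuous and nondecreasing. Its limit at infinity is nonnegative, because $0\in\mathcal K$.

Since $D\to0$ locally uniformly as $\varsigma\to0$, we can fix $\varsigma$ so that $\mathfrak m(\Lambda_*)\le-L$. Choose $\Lambda_0\ge\Lambda_*$ with $\mathfrak m(\Lambda_0)=-L$. Put $\Lambda_j=4^j\Lambda_0$ and $A_j=-\log D(p_{\Lambda_j})$. Then
$$A_j\le2L\Lambda_j,\qquad\mathfrak m(\Lambda_j)-\mathfrak m(\Lambda_{j-1})\le3A_j/\Lambda_j.$$
Thus $\sum A_j/\Lambda_j\ge L/3$. Since $\Lambda_*$ is large, some $j$ satisfies $A_j\ge\Lambda_j^{1-\kappa/4}$. The inequality $A_{j+1}>8A_j$ cannot persist forever, so we may also assume $A_{j+1}\le8A_j$. Take
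$$\Lambda=\Lambda_j,\qquad A=A_j,\qquad\tau=e^{A/20},\qquad\varphi_0=\varphi(p_\Lambda)-\frac A{2\Lambda}\in[-L,L].$$
Maximality of $p_\Lambda$ gives $D\le e^{-A/2}=\tau^{-10}$ on $\{\varphi\ge\varphi_0\}$. So the triple is admissible.

Write $p=(t_0,y_0)$. We have $\tau^{-1}D\lesssim D_*\lesssim\tau^2D$ and $K\ll A$. Hence $\mathcal J_{2\Lambda}(p)\ge\max\mathcal J_{2\Lambda}-A/5$. Therefore
$$\Lambda\varphi(p)=\mathcal J_{2\Lambda}(p)-\mathcal J_\Lambda(p)\ge\Lambda\varphi(p_\Lambda)-A/5,$$
$$\log D(p)=2\mathcal J_{2\Lambda}(p)-\mathcal J_{4\Lambda}(p)\ge-A_{j+1}-2A/5\ge-9A.$$
Both assertions follow. ∎

Fix this triple. Within distance $2\Lambda^{-1/2}$ of $(t_0,y_0)$, the function $w$ depends only on $\varphi$, and
$$|\nabla w|\asymp\Lambda,\qquad|\partial^\nu w|\le C_\nu\Lambda^{|\nu|/2}\quad(|\nu|\ge2).$$
On that ball, $|\mathfrak d|\le e^{C\sqrt\Lambda}D_*(t_0,y_0)$. Every derivative of $\mathfrak d$ is $O(\tau^2)$, hence $O(\tau^{202}D_*(t_0,y_0))$. Define
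$$\mathfrak u=(\mathfrak u_1,\mathfrak u_2)=\frac{e^w\mathfrak d}{b_1\mathsf M}.$$
By interpolation, on the ball of radius $\frac32\Lambda^{-1/2}$ we have
$$|\mathfrak u|\le C,\qquad|\nabla_{t,x}\mathfrak u|\le C_\eta\tau^\eta\ \text{ for every }\eta>0,\qquad|\mathfrak u(t_0,y_0)|\ge\tfrac12. \tag{18}$$

**Lemma 8.** *There is a fixed $\epsilon_0>0$ with the following property. If $\Lambda\le\mu\le\tau^{\epsilon_0}$, $\eta\in\mathbb R^n$ and $\mu/4\le\Lambda+|\eta|\le2\mu$, then*
$$\Big|\int\mathfrak u(t_0,y)\,\chi_\mu(y)\,e^{i\eta\cdot y}\,dy\Big|\le C\mu^{-n-1},\qquad\chi_\mu=\chi_0\big(\mu^{1/2}(y-y_0)\big).$$

*Proof.* **Choice of direction.** The coordinate $z_1$ is a continuous odd function of $e\in S^{n-2}$. Because $n\ge3$, we can choose $e$ so that $\nabla z_1\cdot\eta=0$ at $(t_0,y_0)$. Let $\Theta_0=\nabla z_1/|\nabla z_1|$ and $\zeta=\nabla w+i\eta$ at that point. Since $\nabla z_1\perp\nabla\varphi$, we have $\zeta\cdot\Theta_0=0$, and $|\zeta|\asymp\mu$.

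We work in the region
$$|s-t_0|\le h^{1/2},\qquad|y-y_0|\le\mu^{-1/2},\qquad|(X,S)|\le\Xi:=\mu^{1/2-\kappa^2/4},$$
where $X=\tau(x-y)$ and $S=\tau^2(s-t)$. This region lies in $\mathcal O_2$. On it, $V=0$, $\delta b=O(h^2)$ in $C^1$, and $\hbar^{-1}\le C\mu$.

**A lower bound for the weight.** Replacing $\theta m+\varrho^2$ by $\theta z_n(s,y)$ in $\sigma$ changes $\tau F$ by $O(1)$. After this replacement $\varrho g$ is homogeneous of degree one in $(k,\varrho)$. The proof of Lemma 4(a) then shows that the full Hessian of $F$ in $(k,\varrho)$ is at least $\kappa E/\lambda$.

On the diagonal, $F_{k_j}=0$ for $j\ge1$. Put $\varkappa_0=1-F_\varrho$, evaluated on the diagonal at $(t_0,y_0)$. Since $\mu^{-1/2}\Xi\le1$, Taylor's formula gives
$$\Psi\ge w(t_0,y)+\nabla z_1(t_0,y_0)\cdot X-\varkappa_0S+\frac{c\,|(X,S)|^2}{(K+\Xi)^{1+\kappa}}-C. \tag{19}$$
The quadratic term is at least $c\mu^{\kappa^2/2}$ when $|(X,S)|\ge\Xi/2$.

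At $(t_0,y_0)$, (3) and Lemma 7 give $G^{11}-\varkappa_0=(1+o(1))z_n\gtrsim\Lambda^{-\kappa/2}$. Let $\varkappa$ be either of the two numbers defined by
$$\sqrt\varkappa=\sqrt{G^{11}}\pm i\sqrt{G^{11}-\varkappa_0}.$$
Then $\operatorname{Re}\varkappa=\varkappa_0$ and $|\operatorname{Im}\varkappa|\gtrsim\Lambda^{-\kappa/4}$.

**An approximate solution.** Put $b=b_1(t_0,y)$. Act on functions of $(X,S,y,\tau^{1/2}(s-t_0))$. Omitting memory terms, and terms with coefficients $O(h^{1/2}\mu^C)$, we have
$$h^2P_1=-\partial_S-b\Delta_X,\qquad h(P_2^t-P_1)=\mathcal T:=2b\nabla_y\cdot\nabla_X+(X\cdot\nabla b)\Delta_X+2\nabla b\cdot\nabla_X.$$
For $p\in\Theta_0^\perp$ near $0$, put
$$\Theta(p)=p+\sqrt{1-|p|^2}\,\Theta_0,\qquad\mathsf E=\exp\big(\sqrt{\varkappa/b}\;\Theta(p)\cdot X\big).$$
For a finite sum $\mathsf a=\sum\mathsf a_\nu(y)\partial_p^\nu\delta_0$, define
$$U[\mathsf a]=e^{w(t_0,y)+i\eta\cdot y-\varkappa S}\langle\mathsf a,\mathsf E\rangle .$$
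Each such function is annihilated by $\partial_S+b\Delta_X$.

The part of $\mathcal T\mathsf E/\mathsf E$ that depends on $X$ is $(\varkappa/b)\,X\cdot(\nabla b-(\Theta\cdot\nabla b)\Theta)$. The vector in parentheses is tangent to the sphere, so $\mathcal T\mathsf E$ is a first-order operator in $p$ applied to $\mathsf E$. Since $\Theta(p)\cdot\zeta=p\cdot\zeta$, it follows that
$$\mathcal TU[\mathsf a]=2\sqrt{\varkappa b}\;U[(p\cdot\zeta+\mathcal R)\mathsf a],\qquad\mathcal R=\Theta(p)\cdot\big(\nabla_y+\nabla w(t_0,y)-\nabla w(t_0,y_0)\big)+\mathcal B,$$
where $\mathcal B$ is a first-order operator in $p$ with uniformly smooth coefficients.

Say that $\mathsf a$ has *size* $M$ if $|\nabla_y^j\mathsf a_\nu|\lesssim M\mu^{j/2}\Xi^{-|\nu|}$ for all $j$ and $\nu$. Then $\mathcal R$ multiplies size by $\mu^{1/2}$.

Under the Fourier transform in $p$, multiplication by $p\cdot\zeta$ becomes a directional derivative of polynomials. Integration from the hyperplane Hermitian-orthogonal to $\zeta$ gives a right inverse $\mathcal Y$. It multiplies size by $\Xi/\mu$ and satisfies $\langle\mathcal Y\mathsf a,1\rangle=0$. Put
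$$\mathsf a=\sum_{j\le j_1}(-\mathcal Y\mathcal R)^j(\chi_\mu\delta_0).$$
Then $\langle\mathsf a,1\rangle=\chi_\mu$, and $(p\cdot\zeta+\mathcal R)\mathsf a$ has size $\mu^{1/2-j_1\kappa^2/4}$. Define
$$U_0=\chi_0\big(\tau^{1/2}(s-t_0)\big)\,\chi_0\big((X,S)/\Xi\big)\,U[\mathsf a].$$

**Testing.** By (19), $v_0=e^{-\Psi}U_0$ is bounded, and the errors from the cutoff in $(X,S)$ are $O(\mu^{-\infty})$. Its support has volume at most $h^{n+2+1/2}\mu^{C}$. Choose $j_1$ large and then $\epsilon_0$ small. This gives $\mathrm{Err}\le Ch^{(n+2)/2+1/4}\mu^{-n-2}$, and Proposition 6 yields
$$|\mathcal I(U_0)|\le C\mathsf Mh^{1/2}\mu^{-n-2}.$$

We now compute $\mathcal I(U_0)$ directly. On the diagonal, $\Delta_x$ acts as $\tau^2\varkappa/b$. The operator $\partial_t^{-1}\Delta_x$ acts as $1/b$, up to $O(\mu^{-\infty})$. The terms containing $\nabla\mathfrak d$ carry a factor $h$. By (18),
$$\mathcal I(U_0)=-\mathsf Mh^{1/2}\Big(\int_{\mathbb R}\chi_0\Big)\Big(\int(\varkappa\mathfrak u_1+\mathfrak u_2)(t_0,y)\,\chi_\mu e^{i\eta\cdot y}dy+O(\mu^{-n-2})\Big).$$
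Using both values of $\varkappa$ separates $\mathfrak u_1$ from $\mathfrak u_2$, at the cost of a factor $C\Lambda^{\kappa/4}\le C\mu$. ∎

**Conclusion.** Let $\rho_\mu$ be the function with Fourier transform $\chi_0(\eta/\mu)$. Put $\mu_j=2^j\Lambda$, and let $j_2$ be the largest index with $\mu_{j_2}\le\tau^{\epsilon_0}$. Write
$$\rho_{\mu_{j_2}}=\rho_{\mu_0}+\sum_{j=1}^{j_2}(\rho_{\mu_j}-\rho_{\mu_{j-1}}).$$
Convolve both sides with $\chi_\Lambda\mathfrak u(t_0,\cdot)$ and evaluate at $y_0$.

The $j$-th kernel on the right is concentrated at scale $\mu_j^{-1}$. So in that term we may replace $\chi_\Lambda$ by $\chi_{\mu_j}$, with error $O(\mu_j^{-1})$. Fourier inversion and Lemma 8 then bound the term by $C\mu_j^{-1}$.

By (18), the left side equals $\mathfrak u(t_0,y_0)+O(\tau^{-\epsilon_0/2})$. Therefore
$$\tfrac12\le|\mathfrak u(t_0,y_0)|\le C\Lambda^{-1}+C\tau^{-\epsilon_0/2}.$$
This is impossible for large $\Lambda_*$. Hence $\delta a=\delta b=0$ on $(0,T)\times\Omega$, and Theorem 1 follows by continuity. ∎
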